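# Which free amalgamation classes have finite big Ramsey degrees?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise the relational free amalgamation classes, with finitely many structures of each size, whose Fraïssé limits have finite big Ramsey degrees. There is no restriction on the arities or on the number of forbidden structures. Whenever the degrees are finite, a big Ramsey structure exists. For finitely constrained classes the criterion is decidable. In particular, the limit of a free amalgamation class of $r$-uniform hypergraphs has finite big Ramsey degrees exactly when it is the generic hypergraph or a generic $K_n^{(r)}$-free hypergraph.

## 1. Introduction

Let $A$ be a finite substructure of a countable structure $M$. Its *big Ramsey degree* $d(A)$ is the least $d\le\infty$ such that every finite colouring of $\mathrm{Emb}(A,M)$ takes at most $d$ values in some copy of $M$.

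A *big Ramsey structure* [18] amounts to a family of colourings $\chi_A:\mathrm{Emb}(A,M)\to d(A)$, with all $d(A)$ finite, that is:

- *unavoidable*: each $\chi_A$ takes all $d(A)$ values in every copy of $M$;
- *coherent*: for each embedding $e:A\to B$, the value $\chi_B(f)$ determines $\chi_A(fe)$.

The Nešetřil–Rödl theorem [16] settles the finite Ramsey theory of all free amalgamation classes. We determine when its infinite analogue holds.

### Previous results

Dobrinen [7] proved that the Henson graphs have finite big Ramsey degrees. Zucker [19] extended this to finitely constrained binary free amalgamation classes. Their exact degrees and big Ramsey structures were found in [3]. With infinitely many constraints, finiteness can fail (Sauer [17]).

In higher arity, finiteness was proved for the generic 3-uniform hypergraph in [4]. Braunfeld, Chodounský, de Rancourt, Hubička, Kawach and Konečný [6] proved it for unrestricted structures with finitely many injective relations of each arity greater than one. It fails for hypergraphs with infinitely many edge labels [13].

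Hu [11] recently obtained big Ramsey structures for generic injective structures. He also constructed a finitely constrained ternary class with an infinite vertex degree, leaving the classification open. Aranda et al. [1] announced a conditional Ramsey theorem for type-respecting embeddings. To our knowledge, finiteness was open even for the generic tetrahedron-free 3-uniform hypergraph.

### The criterion

A *fact* of a relational structure is a relation symbol together with a tuple on which it holds. Its *support* is the set of entries of the tuple. A structure is *irreducible* if any two distinct vertices lie in a common support. The *free amalgam* of two structures over their common part is their union, with no further facts.

Throughout, $\mathcal K$ is a class of finite relational structures closed under isomorphisms, substructures and free amalgams. We assume that it has a nonempty member and **finitely many members of each size** up to isomorphism. The latter is automatic in a finite language. The Fraïssé limit of $\mathcal K$ is $M$.

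A *type over* $B\in\mathcal K$ is a structure $p\in\mathcal K$ on $B\sqcup U$ extending $B$, where $U$ is a linearly ordered set of *variables*. Types are identified up to order-preserving renaming of variables. We use the following notation.

- $T(B)$ is the set of types over $B$, and $T_k(B)$ is the finite set of those with variables $[k]$.
- For $X\subseteq U$, the *face* $p_X$ is the substructure on $B\cup X$.
- For $B_0\subseteq B$, the *restriction* $p|B_0$ is the substructure on $B_0\cup U$.
- For a family $\Delta$ of subsets of $U$, we write $p\equiv_\Delta q$ if $p_X=q_X$ for all $X\in\Delta$. We may always assume $\emptyset\in\Delta$.

> **(Ext)** Let $B\subseteq B'$, and let $p\in T(B)$ and $q\in T(B')$ have the same variables. If $p|\emptyset=q|\emptyset$ and $p\equiv_\Delta q|B$, then some $p'\in T(B')$ satisfies $p'|B=p$ and $p'\equiv_\Delta q$.

A *$k$-pattern* is a pair $(W,\Phi)$, where $W\in T(\emptyset)$ and $\Phi$ is a set of pairs $(X,Y)$ with $X\subseteq W$, $Y\subseteq[k]$ and $|X|=|Y|$. For $q\in T_k(B)$, let $\mathrm{Age}(q)$ be the set of $k$-patterns for which some $p\in T(B)$ satisfies
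$$p|\emptyset=W,\qquad p_X=q_Y\quad\text{for all }(X,Y)\in\Phi .$$
For $k=1$, this carries the same information as the age of the set of realisations of $q$.

> **(Fin)** For each $k$, only finitely many sets occur as $\mathrm{Age}(q)$ with $q\in T_k(B)$ and $B\in\mathcal K$.

**Theorem A.** *The following are equivalent.*

1. *$M$ has finite big Ramsey degrees.*
2. *$M$ admits a big Ramsey structure.*
3. *$\mathcal K$ satisfies* (Ext) *and* (Fin).

Call $\mathcal K$ *finitely constrained* if its language is finite and it is defined by forbidding finitely many irreducible induced substructures.

**Theorem B.** *If $\mathcal K$ is finitely constrained, then $M$ has finite big Ramsey degrees if and only if* (Ext) *holds. This is decidable from the list of forbidden structures.*

**Theorem C.**

1. *Let $\mathcal K$ be a free amalgamation class of $r$-uniform hypergraphs, $r\ge2$. The degrees are finite if and only if $\mathcal K$ consists of all such hypergraphs, or of all $K_n^{(r)}$-free ones for some $n\ge r$.*
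2. *In a finite language, let $\mathcal K$ be defined by forbidding injective homomorphisms from a finite family $\mathcal H$ of irreducible structures. Assume, as we may, that deleting any vertex or fact from a member of $\mathcal H$ gives a member of $\mathcal K$. Let $r(H)$ be the largest size of a support in $H$. The degrees are finite if and only if, in each $H\in\mathcal H$, every $r(H)$-element set is a support.*
3. *If all arities are at most two, the degrees are finite if and only if* (Fin) *holds. This happens for continuum many classes in one finite language.*

Theorem A answers, for these classes, Zucker's question whether finite degrees imply a big Ramsey structure [18, 14]. Theorems A and B decide the existence part of [3, Problem 6.3.3] for every class.

By Theorem C(1), the generic tetrahedron-free hypergraph has finite degrees. Forbidding four vertices with three edges gives an infinite degree, which answers [12, Question 8.20]. Theorem C(2) proves the negative answer conjectured for [1, Problem 1.4], whose forbidden structure has four vertices, three binary facts and one ternary fact.

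We do not compute the exact degrees.

### Tools and sources of ideas

Theorems A and B use two external results.

- **Hales–Jewett [8].** For a finite alphabet $\Sigma$ and $c\ge1$ there is $n$ such that every $c$-colouring of $\Sigma^n$ is constant on $\{w(a):a\in\Sigma\}$ for some *variable word* $w$. Here $w\in(\Sigma\cup\{\lambda\})^n$ contains $\lambda$, and $w(a)$ replaces $\lambda$ by $a$.
- **Nešetřil–Rödl [16].** For linearly ordered members $A,B$ of a relational free amalgamation class and $c\ge1$, there is an ordered member $C$ such that every $c$-colouring of the ordered copies of $A$ in $C$ is constant within some ordered copy of $B$.

Ages generalise notions of Sauer and Zucker. Condition (Ext) and our morphisms are related to the type-respecting amalgamation of [1]. Lemma 2.1 is the canonisation argument of [5].

Section 4 adapts ideas from the successor-tree method of [2], notably duplication and free levels, and from combinatorial proofs of the Carlson–Simpson lemma [9, 15]. Auxiliary witnesses, as in Section 5, appear in [7, 19, 6], and uniformly in the size of the coloured set in [11]. The colouring in Section 3 is inspired by those of [6, 13].

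## 2. Rules

A *rule* is a map $\rho:T(A)\to T(B)$ that keeps the variables and satisfies $\rho(p)|\emptyset=p|\emptyset$ and $\rho(p_X)=\rho(p)_X$. For example, restriction is a rule. A rule is a *section* if $A\subseteq B$ and $\rho(p)|A=p$ for all $p$. Free amalgamation with $B$ always gives a section.

**Lemma 2.1.** *Let $\mathcal R$ be a set of pairs $(p,p')\in T(A)\times T(B)$ with $p|\emptyset=p'|\emptyset$. Suppose $\mathcal R$ is closed under taking corresponding faces, and every $p\in T(A)$ occurs as a first coordinate. Then $\mathcal R$ contains the graph of a rule.*

*Proof.* Types over $A$ are the ordered members of a free amalgamation class, in the language of atomic formulas with parameters from $A$.

Fix $p\in T(A)$. Take $\hat p$ given by iterating the Nešetřil–Rödl theorem over the faces of $p$, choose $(\hat p,\hat p')\in\mathcal R$, and colour each set $X$ of variables by $\hat p'_X$. We obtain a copy of $p$ within which $\hat p'_X$ depends only on $\hat p_X$. This defines the required map on the faces of $p$.

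Any finitely many types are faces of a single type, and each $T_k(B)$ is finite. Compactness finishes the proof. ∎

**Lemma 2.2.** *For $k$-types $q,q'$, we have $\mathrm{Age}(q)\subseteq\mathrm{Age}(q')$ if and only if some rule maps $q$ to $q'$.*

*Proof.* Such a rule maps witnesses for patterns to witnesses. Conversely, apply Lemma 2.1 to the pairs $(p,p')$ such that $p|\emptyset=p'|\emptyset$ and $p_X=q_Y$ always implies $p'_X=q'_Y$. ∎

**Lemma 2.3.** *Assume* (Ext), *and let $B\subseteq B'$.*

*(a) If $q\in T(B')$ and $\mathrm{Age}(q|B)=\mathrm{Age}(q)$, then some section maps $q|B$ to $q$.*

*(b) If $g:T(A)\to T(B)$ and $g':T(A)\to T(B')$ are sections with $g'(p)|B=g(p)$ for all $p$, then $g'=\sigma g$ for some section $\sigma:T(B)\to T(B')$.*

*Proof.* Let $\rho:T(B)\to T(B')$ be any rule. Consider the pairs $(p,p')$ such that $p'|B=p$, and $p'_X=\rho(p_X)$ whenever $\rho(p_X)|B=p_X$. Every $p$ occurs, by (Ext) applied to $p$ and $\rho(p)$. Lemma 2.1 gives a section $\sigma$ with $\sigma(p)=\rho(p)$ whenever $\rho(p)|B=p$.

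For (a), take $\rho$ from Lemma 2.2. For (b), take $\rho(p)=g'(p|A)$. ∎

In a structure with universe $\omega$, we also write $\ell$ for the substructure on $\{0,\dots,\ell-1\}$. The type $\mathrm{tp}(U/B)$ is the substructure on $B\sqcup U$, with $U$ in increasing order.

## 3. The conditions are necessary

Give $M$ the universe $\omega$. If its degrees are finite, then for every $k$ there is $d_k$ such that every finite colouring of $k$-element sets takes at most $d_k$ values in some copy. We contradict this when either condition fails.

**Lemma 3.1.** *Let $C\subseteq M$ be a copy of $M$, and let $B\subseteq C\cap\ell$. There is a section $T(B)\to T(\ell)$ all of whose values have the form $\mathrm{tp}(U/\ell)$ with $U\subseteq C\setminus\ell$.*

*Proof.* Every one-variable type over a finite subset of $C$ has infinitely many realisations in $C$. Hence Lemma 2.1 applies to the pairs $(\mathrm{tp}(U/B),\mathrm{tp}(U/\ell))$ with $U\subseteq C\setminus\ell$ finite. ∎

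**Proposition 3.2.** *Finite big Ramsey degrees imply* (Fin).

*Proof.* Colour $\{b\}\cup U$, where $b<U$ and $|U|=k$, by $\mathrm{Age}(\mathrm{tp}(U/b))$.

Given a copy $C$ and $q\in T_k(B)$, embed $B$ in $C$ and choose $b\in C$ above it. Take $\gamma:T(B)\to T(b+1)$ from Lemma 3.1. By Lemma 2.2, $\gamma(q)|b$ has the same age as $q$. Thus every age occurs in every copy.

If there are infinitely many ages, keep $d_{k+1}+1$ of them and merge the others. This gives a contradiction. ∎

**Proposition 3.3.** *Finite big Ramsey degrees imply* (Ext).

*Proof.* Let $B\subseteq B'$, $p\in T_k(B)$, $q\in T_k(B')$ and $\Delta$ witness the failure of (Ext). Then $B\neq\emptyset$, since otherwise $p'=q$ would do.

**The colouring.** For $t\in T_k(b)$ and $n\le\ell\le b$, put
$$R_t(n,\ell)=\{r|n:\ r\in T_k(\ell),\ r\equiv_\Delta t|\ell\}.$$
These finite sets decrease as $\ell$ grows. For $n<b$, let $J_t(n)$ be the least $\ell\in(n,b]$ with $R_t(n,\ell)=R_t(n,b)$. For $a<b<U$ with $|U|=k$, define
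$$c(a,b,U)=\min\{j:J_t^j(0)>a\},\qquad t=\mathrm{tp}(U/b),$$
where $J_t^j$ is the $j$th iterate.

We show that in every copy $C$, the colouring $c$ takes all sufficiently large values. Reducing $c$ modulo $d_{k+2}+1$ then gives a contradiction.

**Words.** Let $Z^n$ be the free amalgam over $B$ of $n$ copies $B'_1,\dots,B'_n$ of $B'$. For $w\in\Delta^n$, define $p[w]\in T_k(Z^n)$ as follows. Start with $p$ and, for each $j$, freely attach over $B\cup w_j$ a copy of $q_{w_j}$ with base $B'_j$.

For a variable word $w$, define $q[w]$ in the same way, starting with $q|B$ and reading $\lambda$ as $[k]$. Then $q[w]$ restricts to $q$ on some $B'_j$, and
$$q[w]_X=p[w(X)]_X\qquad(X\in\Delta).\tag{1}$$

**Choosing bases in $C$.** We choose copies $B_i$ of $B$ and sets $Z_i\supseteq B_i$ in $C$. The $Z_i$ will be pairwise disjoint, and their union will have no fact meeting two of them. Write $m_i=1+\max B_i$.

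Start with any $B_0$. Given $Z_0,\dots,Z_{i-1}$ and $B_i$, use the extension property of $C$ to choose, in this order:

- $B_{i+1}$, above all vertices chosen so far;
- a number $\ell_i$ such that $[m_{i+1},\ell_i)$ meets $C$;
- a Hales–Jewett number $n_i$ for the alphabet $\Delta$, with one colour for each function $\prod_{j<i}T_k(Z_j)\to T_k(\ell_i)$;
- a copy $Z_i$ of $Z^{n_i}$ over $B_i$.

**Claim.** For every $I$ and every sufficiently large $\ell$, some $t\in T_k(\ell)$ realised in $C\setminus\ell$ satisfies the following for all $i\le I$:

(a) $t|Z_i=q[w^i]$ for a variable word $w^i$;

(b) some $p^*\in T_k(\ell_i)$ has $p^*|B_i=p$ and $p^*\equiv_\Delta t|\ell_i$.

To prove this, take $\gamma:T(Z_0\cup\dots\cup Z_I)\to T(\ell)$ from Lemma 3.1. For types $r_j\in T_k(Z_j)$ with $r_j|\emptyset=p|\emptyset$, write $\gamma(r_0,\dots,r_I)$ for the image of their free amalgam over $p|\emptyset$.

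Choose $w^I,\dots,w^0$ in decreasing order. At step $i$, colour $w\in\Delta^{n_i}$ by the function
$$(r_0,\dots,r_{i-1})\mapsto\gamma\big(r_0,\dots,r_{i-1},p[w],q[w^{i+1}],\dots,q[w^I]\big)\big|\ell_i ,$$
and let $w^i$ be a variable word whose substitutions all have the same colour.

Put $t=\gamma(q[w^0],\dots,q[w^I])$. Then (a) holds. Now replace the $i$th argument by $p[w^i(X)]$ and restrict the result to $\ell_i$. This gives a type $p^*$ independent of $X\in\Delta$. It restricts to $p$ on $B_i$. Since $\gamma$ commutes with faces, (1) gives $p^*_X=(t|\ell_i)_X$ for each $X\in\Delta$. The claim follows.

**Conclusion.** By compactness there are types $t_b\in T_k(b)$, $b<\omega$, which restrict to one another and have two properties. Each $t_b$ is realised in $C$ above $b$. For each $i$, conditions (a) and (b) hold for $t_b$ once $b$ is large.

For fixed $n$, the value $J_{t_b}(n)$ is eventually constant in $b$. Call it $J(n)$. Let $m_i\le n<m_{i+1}$ and let $b$ be large. By (b), the set $R_{t_b}(n,\ell_i)$ contains a type restricting to $p$ on $B_i$. By (a) and the failure of (Ext), the set $R_{t_b}(n,b)$ contains none. Hence $J(n)>\ell_i$.

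It follows that $[n,J(n))$ meets $C$ for all $n\ge m_0$. For any sufficiently large $j$, choose $a\in C\cap[J^{j-1}(0),J^j(0))$. Choose $b\in C$ above $a$ so that $J_{t_b}=J$ on $[0,a]$. Finally, choose $U\subseteq C$ above $b$ realising $t_b$. Then $c(a,b,U)=j$. ∎

## 4. A Ramsey theorem

In this section and the next, assume (Ext) and (Fin).

### 4.1. Adding a graph

Let $\mathcal K^+$ consist of the members of $\mathcal K$ expanded by a graph in which every support is a clique. It is again a free amalgamation class with finitely many members of each size.

To *cut* a pair $\{x,y\}$ in a structure $A$ is to delete all facts, including the graph edge, whose support contains both vertices. The result is the free amalgam of $A-x$ and $A-y$. So both classes are closed under cutting.

**Lemma 4.1.** *$\mathcal K^+$ satisfies* (Ext) *and* (Fin).

*Proof.* For (Ext), first solve the problem for the reducts. Use the graph of $p$ on the vertices of $p$, and the graph of $q$ on all other pairs. Then cut all nonadjacent pairs. No prescribed fact is removed.

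The same cutting argument shows that $(W,\Phi)\in\mathrm{Age}(q)$ exactly when:

- its reduct belongs to the age of the reduct of $q$;
- the increasing bijections $X\to Y$, for $(X,Y)\in\Phi$, are graph isomorphisms;
- all images of any one vertex under these bijections have the same neighbours in the base of $q$.

Thus $\mathrm{Age}(q)$ is determined by an age in $\mathcal K$, a graph on $[k]$ and an equivalence relation on $[k]$. ∎

Until the end of Section 5, types refer to $\mathcal K^+$.

### 4.2. Morphisms

Let $\mathbb T$ be the tree of members of $\mathcal K^+$ whose universe is a natural number. Write $A\sqsubseteq B$ if $A$ is an initial segment of $B$. Write $Ax$ for a one-point extension of $A$ with last vertex $x$.

The *horizon* $h(x)$ of a vertex is its largest smaller neighbour, or $-1$ if there is none. Write $p|_{\le a}$ for the restriction of $p$ to the base vertices that are at most $a$.

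A *morphism* $g:A\to B$ consists of an increasing embedding and a section $T(A)\to T(B)$ along it, both denoted by $g$, such that
$$g(p)|_{\le g(a)}\text{ depends only on }p|_{\le a}\qquad(a\in A).\tag{2}$$
Put $g(-1)=-1$, so that (2) also holds for $a=-1$. Morphisms are closed under composition.

A *padding* of $A$ is a section along an inclusion $A\sqsubseteq B$. It is automatically a morphism. Let $P(A,B)$ be the set of these paddings, and put $P(A)=\bigcup_BP(A,B)$.

Given $g:A\to B$ and $Ax$, we define a *lift* $g^x$. Put $a=h(x)$. For $q\in T(Ax)$, let $q^\flat\in T(A)$ be the same structure with $x$ regarded as the first variable. In $g(q^\flat)$, cut all pairs $\{x,b\}$ with $b\in B$ and $b>g(a)$. Then return $x$ to the base as its last vertex. Equivalently,
$$g^x(q)\text{ is the free amalgam of }g(q|A)\text{ and }g(q^\flat)|_{\le g(a)}.\tag{3}$$

The new base does not depend on $q$, and we denote it by $Bx$. No fact of $q$ is cut, and $g^x(q)|B=g(q|A)$. Hence $g^x:Ax\to Bx$ is a morphism. The horizon of $x$ in $Bx$ is $g(a)$.

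**Lemma 4.2.** *$\mathrm{id}^x=\mathrm{id}$ and $(fg)^x=f^xg^x$.*

*Proof.* The first identity is clear. For the second, put $r=g^x(q)$. Then $r|B=g(q|A)$ and $r^\flat|_{\le g(a)}=g(q^\flat)|_{\le g(a)}$. By (2),
$$f(r^\flat)|_{\le fg(a)}=fg(q^\flat)|_{\le fg(a)}.$$
So the two pieces in (3) are the same for $f^x(r)$ and $(fg)^x(q)$. ∎

For $s,s'\in P(D)$, let $(s\otimes s')(p)$ be the free amalgam of $s(p)$ and $s'(p)$ over $p$, listing the new base vertices of $s'$ last. This is an associative operation on $P(D)$ with two further properties.

**(P1)** For $B\sqsupseteq D$ and $s'\in P(D)$, there is $t\in P(B)$ with $ts=s\otimes s'$ for all $s\in P(D,B)$. Indeed, let $t(q)$ be the free amalgam of $q$ and $s'(q|D)$ over $q|D$.

**(P2)** For $s\in P(D)$ and $a\in P(D,Dx)$, we have $s^xa=s\otimes a$. This follows from (3).

### 4.3. Tree maps

The *admissible* morphisms from $\emptyset$ are its paddings. Those from $Ax$ are the morphisms $tg^x$, where $g$ is admissible from $A$ and $t$ is a padding.

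A *tree map* is a family $F$ of morphisms $F_A:A\to F(A)$, $A\in\mathbb T$, such that each $F_{Ax}$ equals $tF_A^x$ for some padding $t$. For $g:A\to B$, put $F\cdot g=F_Bg$. Define products by $(FG)_A=F\cdot G_A$.

If $A\sqsubseteq A'$, then $F(A)\sqsubseteq F(A')$ and $F_{A'}(p)|F(A)=F_A(p|A)$. So for $s\in P(A,A')$, Lemma 2.3(b) gives a padding $s'$ with $F_{A'}s=s'F_A$. Together with Lemma 4.2, this yields, for any padding $s$ of the target of $g^x$,
$$F\cdot(sg^x)=s''(F\cdot g)^x\quad\text{for some padding }s''.\tag{4}$$
Thus tree maps form a monoid acting on admissible morphisms.

Let $\mathcal M_n$ be the submonoid of those $F$ with $F_A=\mathrm{id}$ whenever $|A|<n$. Then $\mathcal M_{|D|}$ acts on $P(D)$. When we define a member of $\mathcal M_{|D|}$ only on extensions of $D$, it is the identity elsewhere.

**Fusion.** Suppose that for every $m\ge n$ we have finitely many requirements on a tree map. Suppose each can be met, starting from any member of $\mathcal M_n$, by right multiplication by a member of $\mathcal M_m$, and is preserved by all such multiplications. Then some $F\in\mathcal M_n$ meets all the requirements. Indeed, meet them successively and take $F=G_nG_{n+1}\cdots$ with $G_m\in\mathcal M_m$. Every component of this product stabilises, and the tail after $G_m$ lies in $\mathcal M_{m+1}$.

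To handle unbounded arities, call two morphisms $A\to B$ *$\nu$-equivalent* if they have the same embedding and agree on types with at most $\nu$ variables. For fixed $A,B$ there are finitely many classes. Composition respects $\nu$-equivalence, and $(\nu+1)$-equivalent morphisms have $\nu$-equivalent lifts. A set or colouring is *$\nu$-invariant* if it respects these classes.

### 4.4. The pigeonhole principle

For $\mathcal Y\subseteq P(B)$ and $G\in\mathcal M_{|B|}$, put $G^{-1}\mathcal Y=\{s:G\cdot s\in\mathcal Y\}$. Call $\mathcal Y$ *large* if all these sets are nonempty. In that case they are all large.

**Lemma 4.3.** *Let $\mathcal Y\subseteq P(B)$ be large and $\nu$-invariant. There is $s\in P(B)$ such that, for every $Bx$, some padding $t$ satisfies $ts^xP(B,Bx)\subseteq\mathcal Y$.*

*Proof.* First, there is $E\sqsupseteq B$ such that $tP(B,E)$ meets $\mathcal Y$ for every $t\in P(E)$. Otherwise choose a counterexample $t_E$ for each $E$. Put $G_B=t_B$ and $G_{Ax}=t_EG_A^x$, where $E$ is the target of $G_A^x$. Then $G^{-1}\mathcal Y=\emptyset$, contrary to largeness.

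Let $\Sigma$ be a finite set of representatives of the $\nu$-classes in $\bigcup_{Bx}P(B,Bx)$. Identify each word over $\Sigma$ with the $\otimes$-product of its letters. By (P1), every word $u$ has some $s_0\in P(B,E)$ with $s_0\otimes u\in\mathcal Y$. We may take $s_0$ from a fixed finite set of representatives.

Colour $u$ by $s_0$. The Hales–Jewett theorem gives one $s_0$ and a variable word $w$ such that $s_0\otimes w(a)\in\mathcal Y$ for all $a\in\Sigma$. Write $w=w'\lambda w''$, with no $\lambda$ in $w'$, and put $s=s_0\otimes w'$.

Fix $Bx$. For a type $q$ over the target of $s^x$, form $t(q)$ by freely attaching over $q|B$ one structure for each letter of $w''$. For a letter $c\in\Sigma$, attach $c(q|B)$. For $\lambda$, attach a fresh copy of $q|(B\cup\{x\})$.

Then $t$ is a padding. By (P2), $ts^xa=s_0\otimes w(a)\in\mathcal Y$ for $a\in\Sigma\cap P(B,Bx)$. Invariance gives $ts^xa\in\mathcal Y$ for all $a\in P(B,Bx)$. ∎

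**Lemma 4.4.** *For every $\nu$-invariant $\mathcal X\subseteq P(D)$ there is $F\in\mathcal M_{|D|}$ such that $F^{-1}\mathcal X$ is empty or equals $P(D)$.*

*Proof.* For nonempty $S\subseteq P(D,B)$, put
$$\mathcal X_S=\{t\in P(B):tS\subseteq\mathcal X\}.$$
This set is $\nu$-invariant and depends only on which $\nu$-classes $S$ meets. For $G\in\mathcal M_{|B|}$ we have $(G^{-1}\mathcal X)_S=G^{-1}(\mathcal X_S)$. By fusion, after replacing $\mathcal X$ by a preimage, we may assume that every $\mathcal X_S$ is empty or large.

Call $S$ *good* if $\mathcal X_S\ne\emptyset$. Nonempty subsets of good sets are good. If $\{\mathrm{id}_D\}$ is not good, then $\mathcal X=\emptyset$ and we are done. Assume it is good.

A *continuation* of a good $S\subseteq P(D,B)$ is a padding $s\in P(B)$ such that $s^xP(B,Bx)S$ is good for every $Bx$. Lemma 4.3, applied to $\mathcal X_S$, shows that continuations exist. Choose one, $s_S$, for every good $S$.

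Starting from a good $S\subseteq P(D,B)$, we define $G\in\mathcal M_{|B|}$. Along with it we define, for $A\sqsupseteq B$, morphisms $\mu_A:A\to B_A$ and good sets $S_A\subseteq P(D,B_A)$. Put $\mu_B=\mathrm{id}$, $S_B=S$ and
$$G_A=s_{S_A}\mu_A,\qquad \mu_{Ax}=G_A^x,\qquad S_{Ax}=s_{S_A}^x\,P(B_A,B_Ax)\,S_A,$$
where $B_Ax$ is the target of $\mu_A^x$. Then
$$\mu_A\,P(B,A)\,S\subseteq S_A.\tag{5}$$
This is clear for $A=B$. For the induction step, let $b\in P(B,Ax)$ and put $b_0(p)=b(p)|A$. Lemma 2.3(b) gives $\mu_A^xb=a\mu_Ab_0$ for some $a\in P(B_A,B_Ax)$. Hence $\mu_{Ax}bS=s_{S_A}^xa\mu_Ab_0S\subseteq S_{Ax}$.

We next show that $S$ has a continuation *belonging to $\mathcal X_S$*. By largeness, there are $A$ and $b\in P(B,A)$ with $s:=G_Ab\in\mathcal X_S$. Put $r=\mu_Ab$. Then $s=s_{S_A}r$, and $rS\subseteq S_A$ by (5).

Fix $Bx$, and now let $B_Ax$ denote the target of $r^x$. For $a\in P(B,Bx)$, properties (P2) and (P1) give $r^xa=r\otimes a=a'r$ with $a'\in P(B_A,B_Ax)$. Therefore
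$$s^xP(B,Bx)S\subseteq s_{S_A}^xP(B_A,B_Ax)S_A .$$
The right side is good, so $s$ is a continuation.

We may therefore choose $s_S\in\mathcal X_S$ for every good $S$. Repeat the construction of $G$ with these choices, starting from $\{\mathrm{id}_D\}$. By (5), $G_AP(D,A)\subseteq s_{S_A}S_A\subseteq\mathcal X$ for all $A\sqsupseteq D$. ∎

By iteration, Lemma 4.4 extends to any finite number of colours.

**Theorem 4.5.** *Let $\chi$ be a finite $\nu$-invariant colouring of the admissible morphisms from some $A\in\mathbb T$. There is a tree map $F$ such that $\chi(F\cdot g)$ is independent of $g$.*

*Proof.* Induct on the size of the domain, for all $\nu$ at once. The empty domain is covered by Lemma 4.4.

Consider a domain $Ax$. For each admissible $g$ from $A$, let $D$ be the target of $g^x$. Require that $\chi(F\cdot(sg^x))$ be independent of $s\in P(D)$. This requirement depends only on the $(\nu+1)$-class of $g$, so there are finitely many for each value of $|D|$.

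For $G\in\mathcal M_{|D|}$ we have $G\cdot(sg^x)=(G\cdot s)g^x$. Hence Lemma 4.4 and fusion give one $F$ meeting all the requirements.

Apply the induction hypothesis to the $(\nu+1)$-invariant colouring $\chi'(g)=\chi(F\cdot g^x)$, obtaining $F'$. By (4), $\chi(FF'\cdot(sg^x))=\chi'(F'\cdot g)$, which is constant. ∎

## 5. The conditions are sufficient

We place $M$ in an enumerated structure $N$ in which every finite subset of $M$ is covered by an admissible morphism with a small domain.

Enumerate $M$ as $v_0,v_1,\dots$, give it the complete graph, and put $M_n=\{v_0,\dots,v_n\}$. Fix a representative type for each age.

For $1\le j\le n$ and $q\in T_j(M_n)$, let $q^*$ be the representative of $\mathrm{Age}(q)$, and let $Z_{n,q}$ be a fresh copy of its base. Lemma 2.2 gives a rule $\rho_{n,q}:T(M_n)\to T(Z_{n,q})$ mapping $q$ to $q^*$. Attach $Z_{n,q}$ to $M\setminus M_n$ so that
$$\mathrm{tp}(U/Z_{n,q})=\rho_{n,q}\big(\mathrm{tp}(U/M_n)\big)\qquad\text{for finite }U\subseteq M\setminus M_n.$$
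These prescriptions are consistent because rules commute with faces.

For each $n\ge1$, also add a one-point structure $z_n$ from the class, joined to $v_n$ by a graph edge. Add no other facts, and call the result $N$. Its finite substructures lie in $\mathcal K^+$, by free amalgamation.

The sets $Z_{n,q}$ and $\{z_n\}$ are called *blocks*. Enumerate $N$ in stages. Stage $0$ is $v_0$. Stage $n\ge1$ lists:

1. the vertex $z_n$;
2. the blocks $Z_{n,q}$, each as an interval, in nondecreasing order of the number of variables of $q$;
3. the vertex $v_n$.

Identify $N$ with $\omega$. Then $h(v_n)=z_n$ for $n\ge1$, and no vertex of a block has a neighbour below that block.

**Lemma 5.1.** *Let $U\subseteq M\setminus M_n$, where $1\le|U|\le n$, and put $q=\mathrm{tp}(U/M_n)$. If $Z_{n,q}\subseteq\ell$ and $\ell\le v_n+1$, then $\mathrm{Age}(\mathrm{tp}(U/\ell))=\mathrm{Age}(q)$.*

*Proof.* Restriction maps $\mathrm{tp}(U/\ell)$ to $q^*$. In the other direction, perform the first $n$ stages of the construction with an arbitrary $p\in T(M_n)$ in place of $M$, and restrict the base to $\ell$. This defines a rule mapping $q$ to $\mathrm{tp}(U/\ell)$. Apply Lemma 2.2. ∎

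**Lemma 5.2.** *For each $k\ge1$ there is $c_k$ such that every $k$-element set $U\subseteq M$ lies in the image of an admissible morphism $A\to\ell$, where $|A|\le c_k$ and $\ell$ is an initial segment of $N$.*

*Proof.* Let $U_\ell$ consist of the members of $U$ in stages later than that of the vertex $\ell$. Call $\ell$ *critical* if $U_\ell\ne\emptyset$ and its types over $\ell$ and $\ell+1$ have different ages.

There are at most $k$ nonempty sets $U_\ell$, and ages decrease as the base grows. By (Fin), the number of critical vertices is bounded in terms of $k$.

By Lemma 5.1, a critical vertex in a stage $n\ge k$ lies in $\{z_n\}$ or in a block $Z_{n,q}$ where $q$ has at most $k$ variables. By (Fin), the sizes of these blocks are bounded in terms of $k$.

Let $E$ consist of $U$, the vertices $z_n$ with $v_n\in U$, all stages before stage $k$, and all blocks containing a critical vertex. Its size is bounded in terms of $k$. It contains every critical vertex, and $h[E]\subseteq E\cup\{-1\}$.

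Put $V_\ell=\{u\in E:h(u)\ge\ell-1\}$. We construct admissible morphisms $g_\ell:E\cap\ell\to\ell$, with domains renumbered increasingly, whose embeddings are the inclusions and which satisfy
$$g_\ell\big(\mathrm{tp}(V_\ell/E\cap\ell)\big)=\mathrm{tp}(V_\ell/\ell).\tag{6}$$
Start with $g_0=\mathrm{id}$. Each step will be a lift or a composition with a padding. Consequently $g_\ell(p)|\ell'=g_{\ell'}(p|E\cap\ell')$ for $\ell'\le\ell$. Write $V=V_{\ell+1}$.

*Case 1: $x=\ell\in E$.* Put $g_{\ell+1}=g_\ell^x$ and $a=h(x)$. We have $V\subseteq V_\ell$ and $\{x\}\cup V\subseteq V_{a+1}$. Apply (3) to $\mathrm{tp}(V/E\cap(\ell+1))$. By (6) at $\ell$ and at $a+1$, the two pieces are $\mathrm{tp}(V/\ell)$ and $\mathrm{tp}(\{x\}\cup V/a+1)$.

Since $x$ has no neighbour between $a$ and $x$, their free amalgam is $\mathrm{tp}(V/\ell+1)$. So the target is $\ell+1$, and (6) holds.

*Case 2: $\ell\notin E$.* Then $V$ consists of $U_\ell$ and some vertices of blocks lying entirely above $\ell$. Since $\ell$ is not critical, Lemma 2.3(a) gives a section $\sigma:T(\ell)\to T(\ell+1)$ mapping $\mathrm{tp}(U_\ell/\ell)$ to $\mathrm{tp}(U_\ell/\ell+1)$. If $U_\ell$ is empty, take any section.

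Modify $\sigma$ by cutting $\{\ell,u\}$ for every variable $u$ not adjacent to $v_0$. It remains a section. The members of $U_\ell$ are adjacent to $v_0$, while the other members of $V$ have no neighbour in $\ell+1$. So the modified section maps $\mathrm{tp}(V/\ell)$ to $\mathrm{tp}(V/\ell+1)$. Put $g_{\ell+1}=\sigma g_\ell$.

The morphism $g_{\max E+1}$ is as required. ∎

For each embedding $e:A\to M$, with $A\in\mathcal K$ nonempty, fix a morphism $g_e:A_e\to\ell$ covering its image as in Lemma 5.2. The *shape* of $e$ is the pair $(A_e,g_e^{-1}e)$. Each $A$ has finitely many shapes.

**Proposition 5.3.** *Given finitely many finite colourings $\chi_i$ of sets $\mathrm{Emb}(A_i,M)$, there is an embedding $f:M\to M$ such that each $\chi_i(fe)$ depends only on the shape of $e$.*

*Proof.* By the extension property, choose for each $B\in\mathbb T$ an embedding $\theta_B$ of its reduct into $M$, so that $\theta_B\subseteq\theta_{B'}$ whenever $B\sqsubseteq B'$.

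For each shape $(A',e')$ of $A_i$, colour the admissible morphisms $g:A'\to B$ by $\chi_i(\theta_Bge')$. These colourings are $0$-invariant. Successive applications of Theorem 4.5 give one tree map $F$ that works for all of them.

As $\ell$ ranges over the initial segments of $N$, the embeddings $\theta_{F(\ell)}F_\ell$ extend one another. Let $f$ be the restriction of their union to $M$. If $e$ has shape $(A',e')$, then $fe=\theta_{F(\ell)}(F\cdot g_e)e'$. Its colour therefore depends only on that shape. ∎

**Proof of Theorem A.** The implication (2)⇒(1) is immediate, and Section 3 proves (1)⇒(3).

Assume (3). Proposition 5.3 bounds $d(A)$ by the number of shapes of $A$. We obtain (2) by compactness; compare the transfer theorems of [14, 11].

List the nonempty members of $\mathcal K$, up to isomorphism, as $A_1,A_2,\dots$. Each $A_i$ has an unavoidable colouring $\chi_i$ with $d(A_i)$ colours. To get one, take a colouring witnessing the lower bound and pull it back from a copy in which it takes exactly $d(A_i)$ values.

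Fix $n$. For $j\le n$, colour $f\in\mathrm{Emb}(A_j,M)$ by the list of all values $\chi_i(fe)$, for $i\le n$ and $e\in\mathrm{Emb}(A_i,A_j)$. In some copy this list takes at most $d(A_j)$ values. In that copy, $\chi_j(f)$ determines the list.

Do this successively for all $j\le n$, pull back, and apply Proposition 5.3. We obtain a coherent unavoidable family $(\chi_1,\dots,\chi_n)$ depending only on shapes. There are finitely many such families for each $n$, and they are closed under truncation. König's lemma gives a big Ramsey structure. ∎

## 6. Finitely constrained classes

We return to the class $\mathcal K$. A *partial structure* on a finite set $V$ consists of a nonempty family $\Gamma$ of subsets of $V$, closed under subsets, and a set of facts with supports in $\Gamma$. A *completion* is obtained by adding facts with supports outside $\Gamma$. A *boundary* on a nonempty set $Z$ is a partial structure in which $\Gamma$ consists of the proper subsets of $Z$.

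A *default* chooses a completion of every boundary on a linearly ordered set, invariantly under order isomorphisms. It determines a *default completion* of every ordered partial structure: treat the sets outside $\Gamma$ in order of increasing size. This operation commutes with restriction to subsets of $V$.

**Lemma 6.1.** *Assume* (Ext). *There is a default such that, whenever an ordered partial structure has a completion in $\mathcal K$, its default completion is in $\mathcal K$.*

*Proof.* Consider a boundary on $Z$ that has a completion in $\mathcal K$. Call such a completion $f$ *safe* if the following holds. Every $C\in\mathcal K$ with this boundary on $Z$ can be turned into a member of $\mathcal K$ inducing $f$ on $Z$, by changing only facts whose support contains $Z$.

We show that a safe completion exists. If $|Z|=1$, every completion in $\mathcal K$ is safe, since we can isolate the vertex. Otherwise write $Z=Y\sqcup\{b\}$. Suppose that each of the finitely many completions $f\in\mathcal K$ has a counterexample $C_f$, and take these disjoint outside $Z$.

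We apply (Ext) twice, with variables $Y$ and with $\Delta$ the family of proper subsets of $Y$. Fix one completion $f_0\in\mathcal K$. First take $p=f_0$ and $q=C_f$. This gives $C'_f\in\mathcal K$ that induces $f_0$ on $Z$ and agrees with $C_f$ on all supports not containing $Y$.

Next let $q$ be the free amalgam of the $C'_f$ over $Z$, and let $p$ be the free amalgam of the $C_f-b$ over $Y$. The resulting $p'$ agrees with each $C_f$ on all supports within $C_f$ that do not contain $Z$. Taking $f$ to be the structure that $p'$ induces on $Z$ contradicts the choice of $C_f$.

Let the default choose a safe completion whenever there is one. Given a completion in $\mathcal K$ of a partial structure, apply safety to the sets $Z\notin\Gamma$ in order of increasing size. No step changes a prescribed support or one already treated. We reach the default completion while staying in $\mathcal K$. ∎

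**Proof of Theorem B.** Let $s$ bound the arities and the sizes of the forbidden structures. By Theorem A, the first assertion follows once we show that (Ext) implies (Fin).

A pattern $(W,\Phi)$ and a type $q\in T_k(B)$ prescribe structures on $W$, on $B$, and on the sets $B\cup X$. The pattern belongs to $\mathrm{Age}(q)$ exactly when these prescriptions agree on overlaps and have a completion in $\mathcal K$.

By Lemma 6.1, both conditions can be checked on the sets $B\cup W_0$ with $W_0\subseteq W$ and $|W_0|\le s$. Thus $\mathrm{Age}(q)$ is determined by its patterns with at most $s$ vertices. There are finitely many such patterns, so (Fin) holds.

An instance of (Ext) likewise asks for a completion of a partial structure, and its restriction to any subset of the vertices is again an instance. By Lemma 6.1, (Ext) holds exactly when some default solves all instances with at most $s$ vertices, under all linear orders. There are finitely many defaults, because a boundary on more than $s$ vertices has a unique completion. This is a finite test. ∎

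## 7. Proof of Theorem C

**Part (2), sufficiency.** Suppose every $r(H)$-subset of each $H\in\mathcal H$ is a support. Given an instance of (Ext) with variables $U$, let $p'$ have exactly the facts of $p$ and of the faces $q_X$, $X\in\Delta$. We must show that $p'\in\mathcal K$.

Suppose $p'$ contains a copy of some $H\in\mathcal H$, not necessarily induced. Since $p\in\mathcal K$, this copy has a vertex $b\in B'\setminus B$. Since $q\in\mathcal K$, it has a fact that is not a fact of $q$. That fact comes from $p$. Its support $S$ meets $B$, and $S\cap U$ lies in no member of $\Delta$.

The set $(S\cap U)\cup\{b\}$ has at most $r(H)$ elements, so it lies in the support of a fact of $H$. This fact involves $b$, and hence comes from some $q_X$. Then $S\cap U\subseteq X$, a contradiction. So (Ext) holds, and Theorem B applies.

**Part (2), necessity.** Suppose some $r(H)$-subset of $H$ is not a support. Then $r(H)\ge2$, by irreducibility. Exchanging one vertex at a time, we find a set $Y$ of size $r(H)-1$ and vertices $a,b\notin Y$ such that $Y\cup\{a\}$ is a support and $Y\cup\{b\}$ is not.

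Use $Y$ as the variables, and let $\Delta$ consist of its proper subsets. Put $p=H-b$. Obtain $q$ from $H$ by deleting a fact with support $Y\cup\{a\}$. Both structures belong to $\mathcal K$, and they form an instance of (Ext).

No support in $H$ contains $Y\cup\{b\}$. So a solution would contain every fact of $H$, and (Ext) fails.

**Part (1).** The sufficiency argument above applies to the listed classes, with hyperedges in place of facts.

Conversely, suppose the degrees are finite, so that (Ext) holds. In an $r$-uniform hypergraph, the boundary of an $r$-set has no facts. The default of Lemma 6.1 makes it either an edge or a non-edge. Apply that lemma to a member of $\mathcal K$ in which the supersets of one $r$-set have been left unspecified. It follows that $\mathcal K$ is closed under adding edges or under deleting edges.

In the first case $\mathcal K$ contains every hypergraph, since it contains the edgeless ones. In the second case, consider the non-members of $\mathcal K$ that are minimal under deleting vertices and edges. The necessity argument above did not use finiteness of $\mathcal H$, and shows that they are complete. Hence $\mathcal K$ is one of the listed classes.

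**Part (3).** If all arities are at most two, then in any instance of (Ext), $p$ and $q$ agree on $B\cup X$, where $X=\bigcup\Delta$. The free amalgam of $p$ and $q_X$ is a solution. So (Ext) always holds, and Theorem A gives the first assertion.

Fix an infinite family of pairwise non-isomorphic connected regular graphs, of a common degree $D$ and with edge expansion at least some $\varepsilon>0$ (see [10]). Turn each into a complete graph by colouring its edges red and its non-edges blue. None of these structures embeds in another. Forbidding arbitrary subfamilies therefore gives continuum many free amalgamation classes of graphs with red and blue edges.

We check (Fin) for each of them. Take $q\in T_k(B)$ and a pattern $(W,\Phi)$ with consistent prescriptions. By cutting, the pattern lies in $\mathrm{Age}(q)$ exactly when the completion with no additional facts is in $\mathcal K$.

A forbidden structure $H$ in that completion meets both $B$ and $W$. Its vertices in $W$ realise at most $k$ types over $H\cap B$. A type with a red neighbour in $H\cap B$ is realised at most $D$ times. So at most $kD^2$ red edges of $H$ cross between $B$ and $W$. By expansion, one of the two sides has at most $m=\max(2,\lceil kD^2/\varepsilon\rceil)$ vertices.

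Consequently $\mathrm{Age}(q)$ is determined by its patterns with at most $m$ vertices, together with the set of isomorphism types of the restrictions $q|B_0$ with $|B_0|\le m$. There are finitely many possibilities. ∎

**Remark.** Suppose every forbidden structure is the support of one of its own facts. Then consistent prescriptions can always be completed by adding no facts. So (Ext) holds, and $\mathrm{Age}(q)$ depends only on $q|\emptyset$ and on which faces of $q$ coincide. Theorem A thus recovers the main theorem of [6] for Fraïssé limits with finitely many unary relations, as well as the big Ramsey structures for generic injective structures in [11].
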